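\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thrm}{Theorem}
\renewcommand{\thethrm}{\Alph{thrm}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}[section]

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\acl}{acl}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}
\title{Primitive groups of exponential orbit growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A permutation group $G$ of countably infinite degree is \emph{oligomorphic} if for each $n$ the number $f_n(G)$ of its orbits on $n$-element sets is finite; its \emph{growth constant} is $\gamma(G)=\liminf f_n(G)^{1/n}$. We show that in primitive groups, finite growth constants come only from orders and trees. A closed primitive group with $\gamma(G)<\infty$ is highly homogeneous, or lies in one of two explicit families acting on a circle, or preserves a $D$-relation which embeds every finite binary tree. We then describe the closed primitive groups with $\gamma(G)<3.5608\ldots$, the growth constant of series-reduced trees, and deduce that this number is the least limit point of the growth constants of primitive groups. For example, exactly eleven closed primitive groups have $\gamma(G)\leq 3$.
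\end{abstract}

\section{Introduction}
\subsection{Background}
The sequence $(f_n(G))$ links permutation groups to model theory and to enumeration: if $G$ is the automorphism group of a homogeneous, or just set-homogeneous, relational structure, then it counts finite substructures up to isomorphism. A general reference is \cite{cameron-book}. The group $G$ is \emph{highly homogeneous} if $f_n(G)=1$ for all $n$. By Cameron \cite{cameron76} there are five closed such groups: the symmetric group, and the groups of the dense linear order, betweenness relation, circular order and separation relation. Macpherson \cite{mac} proved that any other primitive group has $\gamma(G)\geq 2^{1/5}$. The sharp bound $\gamma(G)\geq 2$ is due to Simon \cite{simon-few} and Braunfeld \cite{braunfeld}. Bodor \cite{bodor} has classified the closed groups, primitive or not, whose growth has no lower bound of the form $2^n/p(n)$ with $p$ a polynomial.

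The known primitive groups with $1<\gamma(G)<\infty$ are built from circles and trees, and many are collected in \cite{cameron-tree}. The question whether there are examples of any other kind goes back to that paper; see the introduction of \cite{simon-rank1}. Braunfeld \cite[Section 6]{braunfeld} asks more generally for a classification of the groups of at most exponential growth, and for the spectrum of their growth rates.

There are two earlier structure theorems in this direction. Simon \cite{simon-rank1} classified the primitive unstable NIP $\omega$-categorical structures of rank 1, a hypothesis which allows circles but excludes trees. Adeleke and Neumann \cite{AN-jordan} showed that a primitive group with a proper primitive Jordan set is highly transitive or preserves an order-like or treelike relation. A growth bound does not provide Jordan sets, as the dense local order shows.

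\subsection{The main results}
The groups $G_r$, $G_r^{\pm}$ and $C(P)$ below are defined in Section 2.1. The first two act on a dense subset of a circle, and $G_2$ is the group of the dense local order. The group $C(P)$ acts on the leaves of a dense rooted tree and induces the finite 2-transitive group $P$ at each node; we write $\gamma(P)$ for its growth constant. Let $\gamma_\infty=3.5608\ldots$ be the growth constant for rooted trees with $n$ leaves in which each internal vertex has at least two children (see \cite{moon}).

\begin{thrm}\label{A}
Let $G$ be a closed primitive oligomorphic group with $\gamma(G)<\infty$. Then one of the following holds.
\begin{enumerate}
\item[(i)] $G$ is highly homogeneous.
\item[(ii)] $G$ is $G_r$ or $G_r^{\pm}$ for some integer $r\geq 2$, and $\gamma(G)=r$.
\item[(iii)] $G$ preserves a $D$-relation in which every finite binary tree embeds.
\end{enumerate}
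\end{thrm}

\begin{thrm}\label{B}
Let $G$ be a closed primitive oligomorphic group with $\gamma(G)<\gamma_\infty$. Then one of the following holds.
\begin{enumerate}
\item[(i)] $G$ is highly homogeneous, or is one of $G_2,G_2^\pm,G_3,G_3^\pm$.
\item[(ii)] For some finite 2-transitive group $P$, either $G$ or a point stabiliser in $G$ (acting on the other points) has $C(P)$ as a normal subgroup of finite index. In this case $\gamma(G)=\gamma(P)$.
\end{enumerate}
\end{thrm}

\begin{thrm}\label{C}
Let $\Sigma$ be the set of finite growth constants of primitive oligomorphic groups.
\begin{enumerate}
\item[(i)] The least limit point of $\Sigma$ is $\gamma_\infty$. The members of $\Sigma$ below it are $1,2,3$ and those $\gamma(P)$ which are less than $\gamma_\infty$.
\item[(ii)] Exactly eleven closed primitive groups have $\gamma(G)\leq 3$. They are the nine groups in Theorem~\ref{B}(i), and the automorphism groups of the homogeneous binary $C$-set and $D$-set.
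\end{enumerate}
\end{thrm}

Thus $\Sigma$ begins $1,\ 2,\ 2.483\ldots,\ 3,\ \gamma(S_3)$. The third value, and the list of groups attaining the second, were predicted by Simon \cite{simon-few}; see also \cite{BBM}. We do not classify the groups in Theorem~\ref{A}(iii) with $\gamma(G)\geq\gamma_\infty$.

The induction used for Theorem~\ref{B} is adapted from the work of Assari, Hosseinzadeh and Macpherson \cite{AHM} on set-homogeneous hypergraphs. They recover an invariant tree from a hypergraph, and they identify the orbit of a finite set by splitting it at the root and handling each cone separately. We start with no relation from which to recover a tree. So we look for sets which can be rearranged independently of their complements, and call a set with this property a \emph{region}. Exponential growth forces regions to exist. The translates of a suitably chosen region either never cross, and give a tree, or are linearly ordered, and glue to a line or circle. Splitting at the root then gives Theorem~\ref{B}. The study of translates is modelled on \cite{AN-jordan}, and the gluing on \cite{simon-few,simon-rank1}.

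Section 2 describes the examples and develops some facts on indiscernible sequences. Theorem~\ref{A} is proved in Section 3, and Theorems~\ref{B} and~\ref{C} in Section 4. Section 5 lists some questions.

\subsection{Model theory of exponential growth}
We write $G=\Aut(M)$, where $M$ is a countable $\omega$-categorical structure with a relation for each orbit on tuples. Let $\MM$ be a large saturated elementary extension and put $\Gamma=\Aut(\MM)$. Elements of $\MM$ are \emph{points}. If $G$ is primitive then so is $\Gamma$. A \emph{base} is a set $\acl^{\rm eq}(a)$, with $a$ a finite tuple of imaginaries. For a definable set $X$, we let $[X]$ be the base generated by its canonical parameter.

The following standard facts are used freely. Over a base $e$ there are finitely many $n$-types for each $n$, and any $\Gamma_e$-invariant relation is $e$-definable. The finite members of a definable family have bounded size. A sequence which is indiscernible over an imaginary $a$ is indiscernible over $\acl^{\rm eq}(a)$, and also over some finite tuple of points from which $a$ is definable.

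A theory is \emph{monadically NIP} if all its expansions by unary predicates are NIP. By Braunfeld and Laskowski \cite[Theorem 1.2]{BL1}, if $M$ is not monadically NIP then $f_n(G)$ eventually exceeds $\lfloor n/k\rfloor!$ for some $k$. So $\gamma(G)<\infty$ implies that $M$ is monadically NIP. If in addition $M$ is stable and primitive, then $G$ is highly homogeneous, by \cite[Theorems 1.1 and 1.2]{braunfeld}.

\subsection{Notation}
Groups act on the right, and $\Gamma_e$ is the pointwise stabiliser of $e$. \emph{Definable} allows parameters, a \emph{conjugate} is an image under $\Gamma$, and $X^c=\MM\setminus X$. Two sets are \emph{nested} if one contains the other. A family is \emph{laminar} if any two members are nested or disjoint.

All \emph{sequences} and \emph{subsequences} are indexed by orders isomorphic to $\QQ$, unless stated otherwise, and $A+B$ denotes concatenation. If a sequence is partitioned into finitely many parts, then some part contains a subsequence.

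The value of $\gamma$ is unchanged on passing to a subgroup of finite index, or to the stabiliser of a finite tuple $\bar c$. For the latter, note that $f_n(G)$ is non-decreasing, and that there are polynomially many ways to mark $\bar c$ in a finite set.

\section{Preliminaries}
\subsection{Some circles and trees}
Let $r\geq2$, and let $Z$ be a countable dense subset of the unit circle on which $z\mapsto z^r$ is injective. Let $G_r^\pm$ be the group induced on $Z$ by the homeomorphisms of the circle which preserve $Z$ and permute the fibres of this map. The orientation-preserving ones induce a subgroup $G_r$ of index 2. It is the automorphism group of the familiar homogeneous structure $S(r)$, whose relations record the integer part of $r\arg(y/x)/2\pi$. Both groups are closed and primitive, and they do not depend on $Z$. An orbit on $n$-sets is a word of length $n$ in $r$ letters, up to a choice of starting point, initial letter and possibly direction. So both have growth constant $r$.

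For $C$-relations and $D$-relations see \cite{AN} or \cite[Section 2.1]{AHM}. On the leaves of a rooted tree, $C(x;y,z)$ says that some subtree contains $y,z$ and omits $x$. On the leaves of an unrooted tree, $D(x,y;z,w)$ says that the paths from $x$ to $y$ and from $z$ to $w$ are disjoint. Such a tree is \emph{binary} if its internal vertices have two children, or degree three, respectively.

Suppose that $\mathcal F$ is a family of subsets of a set, closed under complements and containing the singletons, and that any two members are nested, are disjoint, or cover the set. Put $D(x,y;z,w)$ if some member contains $x,y$ and omits $z,w$. The axioms (D1)--(D4) for a $D$-relation are then immediate.

Let $P$ be a 2-transitive group on $\{0,\ldots,t-1\}$, where $t\geq2$. A \emph{$P$-tree} is a finite rooted tree in which each internal vertex has at least two children, and carries a $P$-orbit of injections from its children to $\{0,\ldots,t-1\}$. We view it as a structure on its leaves, with relations of arity at most $\max(3,t)$.

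Let $\Omega_P$ be the set of finitely supported functions $\QQ\to\{0,\ldots,t-1\}$, as in the wreath products of \cite[Section 6]{cameron-tree}. A finite subset becomes a $P$-tree if we split it by the values at the first place of disagreement, and repeat. Let $C(P)$ be the group preserving this structure. It contains the maps induced by $\Aut(\QQ,<)$, and the action of $P$ on any one coordinate. Also, the functions with given values on $(-\infty,q]$ form a copy of $\Omega_P$, whose automorphisms extend by the identity. Maps of the first two kinds match the roots of two isomorphic finite subsets, and the third kind then allows induction. So $\Omega_P$ is homogeneous. Hence $C(P)$ is 2-transitive, and $f_n(C(P))$ is the number of $P$-trees with $n$ leaves. The group $C(S_2)$ is that of the homogeneous binary $C$-set, and $\gamma(S_2)=2.483\ldots$ by \cite{otter}.

\begin{lemma}\label{numbers}
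\begin{enumerate}
\item[(i)] If $P$ has degree at least $t$, then $\gamma(P)\geq\gamma(S_t)$.
\item[(ii)] $\gamma(S_t)<\gamma_\infty$ for all $t$, and $\gamma(S_t)\to\gamma_\infty$.
\item[(iii)] $\gamma(S_3)>3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Every $S_t$-tree underlies some $P$-tree.

(ii) For $2\leq t\leq\infty$, let $T_t(x)=\sum a_{t,n}x^n$ count by leaves the rooted trees with between 2 and $t$ children at each internal vertex. Joining two trees at a new root shows that $a_{t,n}/2$ is supermultiplicative in $n$. So the growth constant is $\sup_n(a_{t,n}/2)^{1/n}$. As $a_{t,n}=a_{\infty,n}$ for $t\geq n$, the convergence follows.

In terms of cycle indices, $T_t(x)=\Phi_t(x,T_t(x))$, where
$$\Phi_t(x,y)=x+\sum_{2\leq k\leq t}Z\big(S_k;y,T_t(x^2),T_t(x^3),\ldots\big).$$
Since $T_t\geq T_t^2/2$, each series is finite at its radius of convergence. Suppose that $t$ is finite and that $T_t$ and $T_\infty$ have the same radius $\rho<1$. Then $\Phi_t$ is analytic at $(\rho,T_t(\rho))$, and $\rho$ is a singularity of $T_t$ by Pringsheim's theorem. The implicit function theorem forces $\partial_y\Phi_t(\rho,T_t(\rho))=1$. Differentiating the equation for $T_\infty$ gives $\partial_y\Phi_\infty(x,T_\infty(x))\leq1$ for $x<\rho$, and so for $x=\rho$. This is impossible, since $T_\infty\geq T_t$ and $\Phi_\infty$ dominates $\Phi_t+y^{t+1}/(t+1)!$ coefficientwise.

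(iii) Otherwise $y=T_3(1/3)$ is finite. As $T_3(1/9)\geq1/9$, the equation gives $y\geq \frac7{18}+\frac{y}{18}+\frac{y^2}2+\frac{y^3}6$, which has no positive solution.
\end{proof}

\subsection{Indiscernible sequences}
From now on $M$ is monadically NIP. For an indiscernible sequence $J$ of finite tuples of points, let $W(J)$ be the set of points over which $J$ is not indiscernible. We rely on the following result; related ideas appear in \cite{blumensath}.

\begin{theorem}[{\cite[Theorem 1.1]{BL2}}]\label{BL}
Let $I$ and $J=(\bar a_s:s\in\QQ)$ be indiscernible sequences.
\begin{enumerate}
\item[(i)] (Dp-minimality.) If $I,J$ are mutually indiscernible, then $W(I)\cap W(J)=\emptyset$.
\item[(ii)] (Triviality.) $J$ is indiscernible over $W(J)^c$.
\item[(iii)] If $c\in W(J)$, there is $t\in\mathbb R$ such that $J_{<t}$ and $J_{>t}$ are mutually indiscernible over $c$, and over $c\bar a_t$ if $t\in\QQ$.
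\end{enumerate}
\end{theorem}

In (iii), an open interval of $J$ is indiscernible over $c$ exactly when it does not contain $t$. Indeed, any increasing tuple can be moved into a given interval around $t$ without changing its type over $c$. So $t$ is unique, and we call it the \emph{position} of $c$ in $J$.

\begin{lemma}\label{bounded}
If $J$ is indiscernible over $N$, then the points of $W(J)$ realise at most $2^{\aleph_0}$ types over $N$.
\end{lemma}

\begin{proof}
The set $W(J)$ is a countable union of $J$-definable sets. If the lemma fails, then one of these, $A$ say, realises infinitely many $\psi$-types over $N$ for some formula $\psi$. By repeatedly splitting an infinite set of such types, we find $x_j\in A$ and $\bar b_j$ from $N$, for $j<\omega$, with $\psi(x_j,\bar b_j)\leftrightarrow\neg\psi(x_k,\bar b_j)$ whenever $j<k$. By Ramsey's theorem and compactness, we may replace these by a $J$-indiscernible sequence $(x_j\bar b_j:j\in\QQ)$ with the same pattern, keeping $x_j\in A$ and keeping $J$ indiscernible over $I=(\bar b_j)$. Now $I,J$ are mutually indiscernible and $x_0\in W(I)\cap W(J)$, contrary to dp-minimality.
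\end{proof}

A \emph{line} is an indiscernible sequence of points which is not an indiscernible set. The next lemma reflects the fact that lines are distal in the sense of \cite{simon-distal}.

\begin{lemma}\label{convex}
If $J=A+B+C$ is a line and $A+C$ is indiscernible over a point $c$, then so is $J$.
\end{lemma}

\begin{proof}
Suppose that $c$ has a position $t$ in $J$. Then $A\subseteq J_{<t}$ and $C\subseteq J_{>t}$, so $J'=J_{<t}+J_{>t}$ is indiscernible over $c$. Hence $t$ is the index of a term $a$ of $J$. Shifting $J'$ by an automorphism over $c$, we get a point $a'$ which fills another gap of $J'$, such that $J'\cup\{a'\}$ is a line in which $c$ has its position at $a'$.

We have $a'\in W(J')$. For otherwise, inserting $a'$ anywhere in an increasing tuple from $J'$ would give the type of an increasing tuple, and this type would be invariant under adjacent transpositions. The position of $a'$, in $J'$ and so in $J$, is the gap which it fills. By triviality, a short interval of $J$ around $a$ is indiscernible over $a'$ and the rest of $J$. So $J\cup\{a'\}$ is indiscernible. But $c$ has two positions in it, a contradiction.
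\end{proof}

Fix a line $L$, and consider the sequences $B$ for which $L+B$ is a line. Write $B<B'$ if $L+B+B'$ is a line, or equivalently, if $L+B$ is indiscernible over $B'$. Say that $B$ \emph{leads to} a point $z$ if $B<R$ for some $R$ with $z\in W(R)$. Both relations persist when $B$ and $B'$ are replaced by subsequences. Part (ii) below is the source of the trees: two routes from $L$ to the same point start off together.

\begin{lemma}\label{merge}
\begin{enumerate}
\item[(i)] If $B<B'<B''$, then $L+B+B'+B''$ is a line. In particular, if $B<B'$ and $B'$ leads to $z$, then so does $B$.
\item[(ii)] If $B$ and $B'$ lead to the same point, then after passing to subsequences we have $B<B'$ or $B'<B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{convex} and triviality, $L+B+B'$ is indiscernible over $B''$.

(ii) Let $B<R$ and $B'<R'$ with $W(R)\cap W(R')\neq\emptyset$. By dp-minimality, triviality and symmetry, we may suppose that some term $a$ of $R$ lies in $W(R')$. Then $L+B'$ is indiscernible over $a$.

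Write $B=B_1+B_2$. Over any one point, at least one of $L+B_1$ and $B_2+R$ is indiscernible. Shrink $B'$ so that the same alternative holds for all its terms. In the first case, $B_1<B'$. In the second, $B_2+R$ is indiscernible over $L\cup B'$, so each term of $B_2$ has the same type as $a$ over $L\cup B'$. Then $L+B'$ is indiscernible over $B_2$, so $B'<B_2$.
\end{proof}

\section{Recovering a circle or a tree}
In this section and in Section 4.1, $G$ is primitive and $M$ is monadically NIP and unstable. We construct regions in Section 3.1, and treat the two resulting cases in Sections 3.2 and 3.3.

\subsection{Regions}
\begin{lemma}\label{orth}
Let $A,B$ be sets of points definable over a base $e$. The following conditions are equivalent, and are symmetric in $A$ and $B$.
\begin{enumerate}
\item[(i)] The points of $A$ realise boundedly many types over $B$.
\item[(ii)] Each $e$-indiscernible sequence of tuples from $B$ is indiscernible over $A$.
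\item[(iii)] Tuples from $B$ with the same type over $e$ have the same type over $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Equality of types over $A$, or over $B$, is an $e$-definable equivalence relation. So in (i) `boundedly many' means `finitely many'. If a sequence violates (ii), then some point of $A$ has a position in it. Shifting the sequence over $e$ gives points of $A$ with infinitely many positions, so (i) fails. If (iii) fails, then for some $n$ equality of types over $A$ has infinitely many classes on $B^n$, since otherwise each class is $e$-definable. An $e$-indiscernible sequence of inequivalent tuples then violates (ii). Finally, (iii) implies (i) with $A$ and $B$ interchanged.
\end{proof}

We write $A\perp B$ when these conditions hold. A \emph{region} is a definable set $X\subseteq\MM$ with $X\perp X^c$. Let $K_X$ be the pointwise stabiliser of $[X]\cup X^c$ in $\Gamma$. Let $X^\circ=X\setminus[X]$, a cofinite subset of $X$.

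\begin{lemma}\label{regions}
Let $X,X'$ be regions.
\begin{enumerate}
\item[(i)] The regions form a Boolean algebra containing the finite sets.
\item[(ii)] $K_X$ and $\Gamma_{[X]}$ induce the same group on $X$. If $X\subseteq X'$, then $K_X\leq K_{X'}$ and $X^\circ\subseteq X'^\circ$.
\item[(iii)] If a chain of regions meets only finitely many $\Gamma$-orbits, then its union and its intersection are regions, provided they are definable.
\item[(iv)] If $X^\circ\cap X'^\circ\neq\emptyset$, then $X\cap X'$ is infinite.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Only intersections need an argument. A sequence from $X\cap X'$ which is indiscernible over $[X]\cup[X']$ is indiscernible over $X^c$ and over $X'^c$, and so over their union.

(ii) Put $e=[X]$. For $g\in\Gamma_e$, let $\hat g$ agree with $g$ on $X$ and fix $X^c$. By Lemma~\ref{orth}(iii), $\hat g\in\Gamma$. Let $d$ be an imaginary with finite orbit under the group of all $\hat g$, and let $\bar b$ be a tuple of points defining $d$. Then $H=\{g:d^{\hat g}=d\}$ has finite index in $\Gamma_e$ and contains $\Gamma_{e\bar b}$. So $H$ is the stabiliser in $\Gamma_e$ of the definable set $\bar b^H$, whose canonical parameter is algebraic over $e$. Hence $H=\Gamma_e$.

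In particular each $\hat g$ fixes $e$, so these maps form $K_X$. If $X\subseteq X'$, then $K_X$ stabilises $X'$, so has finite orbits on $[X']$, and so fixes $[X']$ pointwise. The last assertion follows, as $X^\circ$ is the union of the infinite $K_X$-orbits.

(iii) By complementation it suffices to treat the union $U$. There is $m$ such that each member realises at most $m$ types over its complement, and so over $U^c$. Any $m+1$ points of $U$ lie in one member, so the same bound holds for $U$.

(iv) Suppose that $X\cap X'$ is finite, and let $a\in X^\circ\cap X'^\circ$. Choose $g\in K_X$ and $h\in K_{X'}$ moving $a$ out of $X\cap X'$. Then $a^{gh}=a^g\neq a^h=a^{hg}$. The supports of $g$ and $h$ have finite intersection, so $[g,h]$ is a non-identity element of finite support. An infinite primitive group with such an element contains the alternating group \cite[Theorem 3.3D]{DM}. So $M$ is a pure set, contrary to instability.
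\end{proof}

An \emph{entrance} to a set $X$ is a line $L+A$ with $L\subseteq X^c$ and $A\subseteq X$.

\begin{lemma}\label{exist}
There is an infinite co-infinite region, and every such region has an entrance.
\end{lemma}

\begin{proof}
By instability there are a formula $\phi(x,\bar y)$ and an indiscernible sequence $(a_s\bar b_s)$ with $\phi(a_s,\bar b_t)\Leftrightarrow s<t$. Let $A$ and $B$ be the infinite sets defined by $\neg\phi(x,\bar b_0)\wedge\phi(x,\bar b_1)$ and $\neg\phi(x,\bar b_3)\wedge\phi(x,\bar b_4)$. Their points have positions in $[0,1]$ and $[3,4]$ respectively in $J=(\bar b_s)$. Lemma~\ref{bounded}, applied to $J_{<2}$, gives $A\perp B$.

Let $e$ be a base defining $A$ and $B$. Let $X$ be the set of points over which all $e$-indiscernible sequences of tuples from $B$ are indiscernible. Then $X$ is $e$-definable, $A\subseteq X$, $X\perp B$, and $X\cap B\subseteq e$. So $X$ is infinite and co-infinite. Let $I$ be an $e$-indiscernible sequence from $X$, and let $c\notin X$. There is an $e$-indiscernible $I'$ from $B$ with $c\in W(I')$. As $X\perp B$, the sequences $I,I'$ are mutually indiscernible, so $c\notin W(I)$. Hence $X$ is a region.

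Now let $X$ be any infinite co-infinite region, and consider the membership relation between points and conjugates of $X$. If it has the order property, we get an indiscernible sequence $L+A$ with $L\subseteq X^c$ and $A\subseteq X$. By NIP this is not an indiscernible set, so it is an entrance.

Suppose instead that the relation is stable. Call an infinite Boolean combination $E$ of conjugates of $X$ \emph{minimal} if no conjugate of $X$ splits it into two infinite parts. By stability, both $X$ and $X^c$ contain minimal sets. Two minimal sets have finite intersection or finite symmetric difference. For each class of minimal sets modulo finite difference, take the union of the corresponding sets $E^\circ$. By Lemma~\ref{regions}(iv), these unions are disjoint. They are infinite, they are permuted by $\Gamma$, and there are at least two. This contradicts primitivity.
\end{proof}

Call an infinite region $Y$ \emph{primitive} if there is no infinite region $X\subsetneq Y$ whose $K_Y$-translates are pairwise equal or disjoint. In this case $Y^\circ=Y$.

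\begin{lemma}\label{prim}
\begin{enumerate}
\item[(i)] Every infinite region contains a primitive region.
\item[(ii)] Let $Y$ be primitive, and let $X\subseteq Y$ be an infinite region whose $K_Y$-translates form a laminar family. Then every finite subset of $Y$ lies in one of these translates.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Otherwise there are regions $Y_0\supsetneq Y_1\supsetneq\cdots$, each witnessing that its predecessor is not primitive. Choose $y\in\bigcap Y_i$. Then $Y_{i+1}$ is invariant over $[Y_i]\cup\{y\}$. By induction all the $Y_i$ are definable over the base generated by $[Y_0]$ and $y$, which is impossible.

(ii) The translates containing $X$ form a chain. Its union $U$ is invariant over $[Y]\cup[X]$, so is a region by Lemma~\ref{regions}(iii). Any translate of $X$ which meets $U$ lies in $U$. So the translates of $U$ are equal or disjoint, and $U=Y$.
\end{proof}

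We now fix a co-infinite primitive region $Y$. Call it \emph{linear} if there is a region $S$, with $\emptyset\neq S\subsetneq Y$, whose $K_Y$-translates form a chain.

\subsection{The non-linear case}
Let $L+A$ be an entrance to $Y$. A tuple defining $Y$ has finitely many positions in $A$, so after shrinking we may suppose that $A$ is indiscernible over $[Y]$. Let $\cA$ be the set of $K_Y$-translates of $A$, up to re-indexing. It is closed under taking subsequences. If $B\in\cA$, then $L+B$ is a line and $W(B)\subseteq Y$. Also, extending $B$ to the left gives $C\in\cA$ with $C<B$.

\begin{lemma}\label{entrance}
\begin{enumerate}
\item[(i)] If $B,B'\in\cA$ and $B<B'$, then $B+B'\in\cA$.
\item[(ii)] $Y=\bigcup_{B\in\cA}W(B)$, and any two members of $\cA$ have a common lower bound in $\cA$.
\item[(iii)] If some member of $\cA$ leads to a point outside $Y$, then $Y$ is linear.
\end{enumerate}
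\end{lemma}

\begin{proof}
(i) Choose $g\in K_Y$ with $B^g=B'$, and put $B_i=B^{g^i}$. By Lemma~\ref{merge}(i), $B_0+B_1+\cdots$ is a line. A tuple defining $Y$ has finitely many positions in it, so some $B_i+B_{i+1}$ is indiscernible over $[Y]$. Now apply $g^{-i}$.

(ii) Write $B\approx B'$ if $B,B'$ have a common lower bound in $\cA$. If $C<B,B'$ and $C'<B',B''$, then $C$ and $C'$ both lead to any term of $B'$. By Lemma~\ref{merge}, a subsequence of one of them is below both $B$ and $B''$. So $\approx$ is an equivalence relation. In the same way, $W(B)\cap W(B')\neq\emptyset$ implies $B\approx B'$.

Let $X$ be the union of the sets $W(B)$ with $B\approx A$. Its $K_Y$-translates are equal or disjoint, so $X$ is definable over $[Y]$ and any one of its points. Each $B\approx A$ is indiscernible over $X^c$. It also has the same type as $A$ over $X^c$: if $C<A,B$, then $C+A$ and $C+B$ lie in the class of $A$, by (i). So over any small subset of $X^c$, each point of $X$ is conjugate to a point of $W(A)$. By Lemma~\ref{bounded}, $X$ is a region. As $Y$ is primitive, $X=Y$, and there is just one $\approx$-class.

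(iii) Since $K_Y$ fixes $Y^c$, all members of $\cA$ lead to the same point. For $y\in Y$, let $\cA_y$ consist of those $B\in\cA$ such that $B<R$ for some $R\in\cA$ with $y\in W(R)$. Put $S_y=\bigcup_{B\in\cA_y}W(B)$. This set is definable and non-empty, and it omits $y$ by uniqueness of positions. If $B\in\cA_y$ and $C<B$ in $\cA$, then $C+B\in\cA_y$. So the argument in (ii) shows that $S_y$ is a region.

It remains to show that the $S_y$ form a chain. Suppose that $x\in S_y\setminus S_{y'}$ and $x'\in S_{y'}\setminus S_y$. Choose $B_1+B_2\in\cA_y$ and $B_1'+B_2'\in\cA_{y'}$ with $x\in W(B_1)$ and $x'\in W(B_1')$. By Lemma~\ref{merge}(ii) and symmetry, we may suppose that $B_2<B_2'$. Then $B_1\in\cA_{y'}$, so $x\in S_{y'}$, a contradiction.
\end{proof}

For the rest of this subsection $Y$ is not linear, and its conjugates are called \emph{branches}.

\begin{lemma}\label{nested}
Branches $Y_1,Y_2$ which have entrances $L+A_1$ and $L+A_2$, with the same $L$, are nested or disjoint.
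\end{lemma}

\begin{proof}
Suppose that $y\in Y_1\cap Y_2$, $z_1\in Y_1\setminus Y_2$ and $z_2\in Y_2\setminus Y_1$. Define $\cA_i$ from $Y_i$ as above. By Lemma~\ref{entrance}(ii), some $B_i\in\cA_i$ leads to both $y$ and $z_i$. By Lemma~\ref{merge} we may suppose that $B_1<B_2$. Then $B_1$ leads to $z_2$, contrary to Lemma~\ref{entrance}(iii).
\end{proof}

\begin{proposition}\label{tree}
Any two branches are nested, are disjoint, or cover $\MM$. Every branch contains two disjoint branches.
\end{proposition}

\begin{proof}
Let $X,X'$ be branches which meet and are not nested, and put $O=(X\cup X')^c$.

\medskip
\emph{Claim 1.} $O$ is finite.

\emph{Proof of Claim.} Otherwise $X\cup X'$ has an entrance $L+A$, and we may suppose that $A\subseteq X$. For $k\in K_{X'}$, the branch $X^k$ has the entrance $L+A^k$ and contains $X\setminus X'$. By Lemma~\ref{nested} these branches form a chain. So the $K_{X'}$-translates of $X\cap X'$ form a chain, and $X'$ is linear, a contradiction.

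\medskip
\emph{Claim 2.} $O$ is empty.

\emph{Proof of Claim.} Suppose that $o\in O$, and let $Z$ be any branch containing $o$. Then $Z$ meets $X$, for otherwise $Z$ and $X'$ would contradict Claim 1. Likewise $Z$ meets $X'$. By Claim 1 again,
\begin{equation}\tag{$*$}
\text{for each $U\in\{X,X'\}$, either $Z^c\cap U=\emptyset$ or $Z^c\setminus U$ is finite.}
\end{equation}
Fix such a $Z$ and put $V=Z^c$. As $V$ is infinite, we may suppose that $V\setminus X$ is finite. The branches $Z^k$, for $k\in K_X$, all contain $o$. So by Claim 1, any two of the sets $V^k$ are nested or have finite intersection. By Lemma~\ref{regions}(ii) and (iv), the $K_X$-translates of $V^\circ\cap X$ form a laminar family.

Choose a point of $X\cap X'$ and a point of $X\cap(X'^c)^\circ$; the latter exists as $O$ is finite. By Lemma~\ref{prim}(ii), both lie in some $(V^k)^\circ$. By Lemma~\ref{regions}(iv), $V^k\cap X'$ and $V^k\setminus X'$ are infinite. This contradicts $(*)$ for $Z^k$, and proves the claim.

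\medskip
For the last assertion, let $L+A_1+A_2$ be an entrance to $Y$, with $A_1+A_2\subseteq Y$. Some $\sigma\in\Gamma$ maps $L$ onto $L+A_1$, and $A_1+A_2$ onto $A_2$. Then $L+A_2$ is an entrance to $Y^\sigma$, and Lemma~\ref{nested} gives $Y^\sigma\subsetneq Y$. The $K_Y$-translates of $Y^\sigma$ form a laminar family. They do not form a chain, so two are disjoint.
\end{proof}

\subsection{The linear case}
Now suppose that $Y$ is linear, as witnessed by $S$. For $x,y\in Y$, put $x\leq y$ if each translate of $S$ which contains $y$ contains $x$. This is a $K_Y$-invariant total quasi-order with more than one class. By Lemma~\ref{regions}(iii), the sets $\{x:x\leq y\}$ are regions, and then so are all definable convex subsets of $Y$. Hence any invariant convex equivalence relation with more than one class has finite classes.

In particular the classes of $\leq$ are finite. Call two points equivalent if finitely many points lie between them, and call the classes \emph{beads}. The beads are finite and densely ordered, and there is no end bead since $Y=Y^\circ$. An \emph{interval} is the set of points strictly between two beads.

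\begin{lemma}\label{chart}
There is an interval $U$ whose beads have a colouring by finitely many dense colours, with the following property. For each interval $T\subseteq U$, two increasing tuples of beads of $T$ lie in the same $K_T$-orbit if and only if they have the same sequence of colours.
\end{lemma}

\begin{proof}
Let $T$ be a definable convex union of beads with no end bead. A \emph{cut} of $T$ is a definable partition of its beads into non-empty lower and upper parts. Call $T$ \emph{good} if the $K_T$-translates of each cut are dense in $T$. The set $Y$ is good, because being separated by no translate of a given cut is an invariant convex equivalence relation. Suppose that $T$ is good, and let $p$ be a bead of $T$.

We first show that $K_{T_{>p}}$ fixes no cut $\alpha$ of $T_{>p}$. There is $m$ such that each $K_{T_{>y}}$ has at most $m$ orbits on $T_{>y}$, and so fixes fewer than $m$ of its cuts. If $\alpha$ were fixed, we could choose $K_T$-translates $(p_i,\alpha_i)$ of $(p,\alpha)$, for $1\leq i\leq m$, with $\alpha_{i+1}$ strictly between $\max(p_1,\ldots,p_i)$ and $\alpha_i$. Take a bead $y$ above all the $p_i$ and strictly below $\alpha_m$. Then $K_{T_{>y}}$ lies in each $K_{T_{>p_i}}$, so fixes $m$ cuts, a contradiction.

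Next, $T_{>p}$ is good. By the last paragraph, the $K_{T_{>p}}$-translates of any cut are unbounded above. If none separates the beads $y<y'$, then the infimum of those above $y$ is a cut of $T_{>y}$ fixed by $K_{T_{>y}}$. This again contradicts the last paragraph. By symmetry $T_{<p}$ is good, and so every interval is good.

Thus for each interval $T$ the $K_T$-orbits on beads are dense. Their number is bounded independently of $T$. Choose $U$ to maximise it, and take its orbits as colours. For $T\subseteq U$, the $K_T$-orbits are then the traces of the colours. The statement for tuples follows by moving one bead at a time, from left to right.
\end{proof}

Let $r$ be the number of colours. A \emph{chart} is a conjugate of the ordered set $U$ which is definable over $M$. For a chart $U$, let $\widehat U\cong\mathbb R$ be the Dedekind completion of the set of beads of $U\cap M$. Intervals around points of $\widehat U$ are taken with ends in $M$.

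If $X$ is a region, then $K_{X\cap U}\leq K_U$ fixes $U\setminus X$ and has finitely many orbits on $X\cap U$. So $X\cap U$ is the union of a finite set and finitely many convex sets of beads. In particular, if it is infinite then it contains an interval.

\begin{lemma}\label{glue}
Let $U,U'$ be charts, and let $\alpha\in\widehat U$ and $\alpha'\in\widehat{U'}$. Suppose that each interval around $\alpha$ meets each interval around $\alpha'$. Then some interval $T'$ around $\alpha'$ is a convex subset of $U$, with the same beads and the same or the opposite order, and this identifies $\alpha'$ with $\alpha$.
\end{lemma}

\begin{proof}
Choose intervals $T_1<T_2<T_3$ of $U$, with $T_2$ around $\alpha$. Intervals around $\alpha'$ can omit arbitrarily many points of $T_1$ and $T_3$. So for one of them, $T'$ say, both $T_1\setminus T'$ and $T_3\setminus T'$ are infinite, and so contain intervals. By Lemma~\ref{chart} there is an increasing $[U]$-indiscernible sequence of points $J=L+R$ with $L\subseteq T_1\setminus T'$ and $R\subseteq T_3\setminus T'$. We have $W(J)\subseteq U$, and $T_2\subseteq W(J)$ by triviality.

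By Lemma~\ref{regions}(iv), $T_2\cap T'$ is infinite. So it contains an interval of $U'$, and meets every $K_{T'}$-orbit on $T'$. Since $K_{T'}$ fixes $J$, it follows that $T'\subseteq W(J)\subseteq U$.

Now $K_{T'}\leq K_U$ fixes each of the finitely many maximal infinite convex pieces of $T'$ in $U$. Each piece meets every orbit, so $T'$ is a single piece, with no end bead. If $x,y\in T'$ lie in different beads of one chart, then the group of a short interval around $y$ fixes $x$ and has infinite orbit on $y$. So they lie in different beads of the other chart too.

Let $E$ be a colour class of beads of $T'$, in the sense of $U'$. It is dense in both orders. By Lemma~\ref{chart} the orders agree on $E$, after reversing one if necessary. The stabiliser in $K_{T'}$ of any other bead $x$ has two orbits on $E$, so $x$ determines the same cut of $E$ in both orders. Hence the orders agree on $T'$. The hypothesis now identifies $\alpha'$ with $\alpha$.
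\end{proof}

\begin{proposition}\label{circle}
If $r=1$ then $G$ is highly homogeneous. Otherwise $G$ is $G_r$ or $G_r^\pm$.
\end{proposition}

\begin{proof}
Glue the countably many spaces $\widehat U$ along common intervals as in Lemma~\ref{glue}. By that lemma the result is Hausdorff, so it is a 1-manifold $\mathcal X$ on which $G$ acts. The lemma also gives an equivariant map $M\to\mathcal X$ whose fibres are the beads. By primitivity this map is injective and $\mathcal X$ is connected. So $\mathcal X$ is a line or a circle.

On a common interval $T$, the colours of both charts are the $K_T$-orbits. So the colours form an $r$-sheeted covering $\widetilde{\mathcal X}\to\mathcal X$, and $M$ lifts equivariantly to a dense subset of $\widetilde{\mathcal X}$. By primitivity $\widetilde{\mathcal X}$ is connected. Thus for $r\geq2$ the covering is $z\mapsto z^r$, and $G\leq G_r^\pm$.

Suppose that a tuple from $M$ can be moved continuously in $\widetilde{\mathcal X}$ to another, keeping its projections distinct. We can approximate the motion by finitely many steps. Each step replaces one entry by a point of the same colour, within an interval containing no other entry, and so preserves the type by Lemma~\ref{chart}. Hence the two tuples lie in one $G$-orbit. If $r=1$, any two $n$-sets are related in this way. If $r\geq2$, so are any two tuples in the same $G_r$-orbit, and $G_r\leq G$ as $G$ is closed.
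\end{proof}

\emph{Proof of Theorem~\ref{A}.} By Section 1.3 we may assume that $M$ is monadically NIP and unstable. If $Y$ is linear, apply Proposition~\ref{circle}. Otherwise, by Proposition~\ref{tree}, the branches, the singletons and their complements define a $\Gamma$-invariant $D$-relation. Repeatedly choosing two disjoint branches inside a branch realises every finite binary tree. The relation is $\emptyset$-definable, so the same holds in $M$. \hfill$\Box$

\section{The case $\gamma(G)<\gamma_\infty$}
We show that below $\gamma_\infty$ the tree of Section 3.2 carries no structure beyond a finite group at each node.

\subsection{Orbits inside a branch}
Assume that $Y$ is not linear. Let $\cL$ be the laminar family of branches contained in $Y$. The \emph{clusters} of a finite set $B\subseteq Y$ are the non-empty sets $B\cap Z$ with $Z\in\cL$.

\begin{lemma}\label{inside}
\begin{enumerate}
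\item[(i)] Let $X\subseteq X'$ be branches. Every finite subset of $X'$ has a $K_{X'}$-translate in $X$. Two tuples from $X$ in the same $K_{X'}$-orbit are in the same $K_X$-orbit.
\item[(ii)] If $a,b\in Y$ are distinct, some member of $\cL$ contains exactly one of them.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first assertion is Lemma~\ref{prim}(ii). It gives a surjection from the $K_X$-orbits on $X^n$ to the $K_{X'}$-orbits on $X'^n$. As $X$ and $X'$ are conjugate, these finite sets have the same size.

(ii) By primitivity some branch $X$ contains $a$ but not $b$, say. We may suppose that $X\not\subseteq Y$, so $X\cup Y=\MM$. Put $V=X^c\subseteq Y$. By (i) there is a branch $Z\subsetneq Y$ containing $a,b$, and Proposition~\ref{tree} gives $V\subseteq Z$. The $K_Y$-translates of $V$ form a laminar family. So one of them, $V^h$, contains $b$ and a point of $Y\setminus Z$. By Proposition~\ref{tree}, $X^h$ is disjoint from $Z$, and so $X^h\subseteq X$.

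Choose $w\notin Y$. By (i) there is $k\in K_X$ with $a,w\in X^{hk}$. The branch $Z^k$ contains $b$ and omits $a$ and $w$. By Proposition~\ref{tree} it lies in $Y$.
\end{proof}

\begin{lemma}\label{twotrans}
Suppose that $\gamma(G)<2+\sqrt3$. Then any two points of $Y$ lie in disjoint members of $\cL$, and $K_Y$ is 2-transitive on $Y$.
\end{lemma}

\begin{proof}
In each of three cases we realise a class of trees by finite subsets of $Y$, so that the subtrees are exactly the clusters. The tree is then an invariant of the set under the stabiliser of a fixed finite tuple. If $u(x)$ is the exponential generating function of the labelled trees, its coefficients are lower bounds for the numbers of unlabelled trees. Each $u$ below has a unique dominant singularity, of square-root type, and $\gamma(G)$ is at least the reciprocal of its radius.

Suppose that the first assertion fails. By Lemma~\ref{inside}(ii) there are $a\in Y$ and $X\in\cL$, with $a\notin X$, such that each member of $\cL$ containing $a$ contains $X$. By conjugacy, such a pair occurs inside every member of $\cL$. So in any member we can build a set in three ways: take one point; take such a point $a$ and a set built in $X$; or take the union of two sets built in disjoint members. Laminarity shows that there are no clusters other than the sets occurring in the construction. Here $u=x+xu+u^2/2$, with radius $2-\sqrt3$, a contradiction.

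Suppose that $K_Y$ has at least two orbits on $Y$. By Lemma~\ref{inside}(i), each member of $\cL$ meets them all. So we realise the binary trees with leaves of two colours. Here $u=2x+u^2/2$, with radius $1/4$, a contradiction.

Thus $K_X$ is transitive on $X$ for every branch $X$. For disjoint $X,X'\in\cL$, the set $X\times X'$ therefore lies in one $K_Y$-orbit. Every orbit on pairs of distinct points arises in this way inside every member of $\cL$. If there is more than one, choose two which are both symmetric or are each other's reverse. We then realise the binary trees with an independent choice between these at each internal vertex. Here $u=x+u^2$, again with radius $1/4$.
\end{proof}

Note that $\gamma_\infty<2+\sqrt3$. The next proof is the induction of \cite[Section 3.1]{AHM}, with Lemma~\ref{inside}(i) taking the place of a known homogeneous structure.

\begin{proposition}\label{Ptrees}
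Suppose that $\gamma(G)<\gamma_\infty$. For some finite 2-transitive group $P$, the finite subsets of $Y$ carry $K_Y$-invariant structures of $P$-trees. Every $P$-tree occurs, and every isomorphism between them is induced by $K_Y$.
\end{proposition}

\begin{proof}
A \emph{node} is a set $N(a,b)=\bigcap\{Z\in\cL:a,b\in Z\}$, with $a\neq b$ in $Y$. A member of $\cL$ which meets a node $N$ contains $N$ or is contained in it. Call two points of $N$ equivalent if they lie in a member of $\cL$ properly contained in $N$. By Lemma~\ref{twotrans} and laminarity this is an equivalence relation; its classes are the \emph{cones} at $N$. Any finite subset of a cone lies in a member of $\cL$ inside that cone. If $c,d$ lie in different cones at $N$, then $N(c,d)=N$.

Since $K_Y$ is 2-transitive, it is transitive on nodes, and the stabiliser of a node induces a 2-transitive group $P$ on its cones. We allow $P$ to be infinite for the moment. Label the cones at one node by the domain of $P$, and transport the labelling by $K_Y$. This gives a $P$-orbit of labellings at each node.

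Let $B\subseteq Y$ be finite with $|B|\geq2$. Its maximal proper clusters $B_1,\ldots,B_k$ partition it. They are the non-empty traces on $B$ of the cones at its \emph{root} $N(a,b)$, where $a\in B_1$ and $b\in B_2$. Recursively, $B$ becomes a $P$-tree. By Lemma~\ref{inside}(i), any finite subset of $Y$ can be moved into any cone, so every $P$-tree occurs.

Let $\sigma:B\to B'$ be an isomorphism of $P$-trees. We show by induction on $|B|$ that $K_Y$ induces $\sigma$; the case $|B|=1$ is clear. After applying an element of $K_Y$, we may suppose that $B$ and $B'$ have the same root, and that $B_i$ and $\sigma(B_i)$ lie in the same cone for each $i$. Choose $Z_i\in\cL$ inside this cone and containing both. By induction, $\sigma|_{B_i}$ is induced by $K_Y$. By Lemma~\ref{inside}(i) it is induced by some $g_i\in K_{Z_i}$. The $Z_i$ are disjoint, so $g_1\cdots g_k$ induces $\sigma$.

Finally, if $P$ had infinite degree, then all the trees counted by $T_\infty$ would occur as systems of clusters, giving $\gamma(G)\geq\gamma_\infty$.
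\end{proof}

\subsection{Proofs of Theorems~\ref{B} and~\ref{C}}
\emph{Proof of Theorem~\ref{B}.} By Section 1.3 and Proposition~\ref{circle}, we may assume that $M$ is unstable and $Y$ is not linear. There are two cases.

If no two branches cover $\MM$, put $\Omega=\MM$, $\Gamma^*=\Gamma$ and $G^*=G$. Otherwise, fix $w\in M$ and put $\Omega=\MM\setminus\{w\}$, $\Gamma^*=\Gamma_w$ and $G^*=G_w$. In each case the family $\cB$ of branches contained in $\Omega$ is laminar and $\Gamma^*$-invariant.

Every finite $B\subseteq\Omega$ lies in a member of $\cB$. In the first case, the union of the chain of branches through a point is a block for $\Gamma$, so equals $\MM$. In the second case, Lemma~\ref{twotrans} gives a branch $Z$ which contains $w$ and misses $B$. By conjugacy $Z$ contains the complement $V$ of a branch. As $K_Z$ is transitive on $Z$, we may suppose that $w\in V$, and then $B\subseteq V^c\in\cB$.

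It follows that $\cB$ is directed under inclusion. So $H=\bigcup_{X\in\cB}K_X$ is a normal subgroup of $\Gamma^*$. We may suppose that $Y\in\cB$. By Lemma~\ref{inside}(i), each $H$-orbit on $\Omega^n$ meets $Y^n$ in exactly one $K_Y$-orbit. So the structure in Proposition~\ref{Ptrees} extends $H$-invariantly to $\Omega$, and two tuples lie in the same $H$-orbit exactly when they are isomorphic as $P$-trees. We take as its relations the $H$-orbits of arity at most $\max(3,t)$, where $t$ is the degree of $P$.

Lying in the same $H$-orbit is a $\Gamma^*$-invariant equivalence relation on $\Omega^n$ with finitely many classes. So these relations are definable over $M$. The extension property which expresses homogeneity is first-order, and so passes to $\Omega\cap M$. This countable structure is therefore homogeneous, and its age is the class of $P$-trees. By Fra\"iss\'e's theorem it is isomorphic to $\Omega_P$. Its automorphisms preserve all $H$-orbits, so belong to $G^*$. Thus $C(P)$ is the kernel of the action of $G^*$ on a finite set of relations. It is normal of finite index, and $\gamma(G)=\gamma(G^*)=\gamma(P)$. \hfill$\Box$

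\medskip
\emph{Proof of Theorem~\ref{C}.} (i) Taking the closure of a group does not change its orbits on finite sets. So Theorem~\ref{B} and the examples in Section 2.1 give the members of $\Sigma$ below $\gamma_\infty$. If $c<\gamma_\infty$, then by Lemma~\ref{numbers} the groups $P$ with $\gamma(P)\leq c$ have bounded degree. Hence $\Sigma\cap[1,c]$ is finite. By Lemma~\ref{numbers}(ii), $\gamma_\infty$ is a limit point.

(ii) Suppose that $G$ is as in Theorem~\ref{B}(ii) and $\gamma(G)\leq3$. By Lemma~\ref{numbers}, $P=S_2$. In the notation of the last proof, $G^*$ preserves the $C$-relation given by $\cB$, so $G^*=C(S_2)$. In the first case this identifies $G$.

In the second case, $G$ preserves the $D$-relation given by the branches. Every 3-set or 4-set in a binary tree has a cluster of size two. So $D$ is determined by $C$, and $C(x;y,z)\Leftrightarrow D(w,x;y,z)$. Hence $(M,D)$ is the homogeneous binary $D$-set, and $\Aut(M,D)_w=C(S_2)=G_w$. As $G$ is transitive, $G=\Aut(M,D)$. Conversely, these two groups are primitive with growth constant $\gamma(S_2)<3$. \hfill$\Box$

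\section{Further questions}
Three of the groups in Theorem~\ref{C}(ii) are those of the hypergraphs $N_3$, $M_4$ and $M_6$ of \cite{AHM}. The fourth hypergraph constructed there, $M_3$, has growth constant 4, and so lies beyond the range of Theorem~\ref{B}. Lemma~\ref{inside} holds for every finite growth constant, and may give a start on the following.

\begin{problem}
Classify the groups in Theorem~\ref{A}(iii) with $\gamma_\infty\leq\gamma(G)\leq4$.
\end{problem}

Theorem~\ref{C} describes the bottom of $\Sigma$ in terms of the numbers $\gamma(P)$. We have compared these with $\gamma_\infty$ only for symmetric groups.

\begin{problem}
Which finite 2-transitive groups $P$ have $\gamma(P)<\gamma_\infty$?
\end{problem}

\begin{problem}
Is $\Sigma$ well-ordered? If so, what is its order type?
\end{problem}

\end{document}
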